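\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}{Remark}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}
\begin{center}
{\bf\large Domains of quadratic growth over the algebraic closure\\ of a finite field}\\
\vspace{5mm}
AMS Subject Classification: 16P90, 16R20, 16K40\\
Keywords: division algebras, GK dimension, polynomial identities, noncommutative surfaces
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $k$ be the algebraic closure of a finite field. We prove that every finitely generated $k$-algebra that is a domain of quadratic growth satisfies a polynomial identity. The quotient division algebras of these domains are therefore exactly the finite dimensional central division algebras over function fields of surfaces. This gives the birational classification of noncommutative affine surfaces over $k$, in the form suggested by Artin's conjecture. No noetherian or homological hypothesis is made, and nothing is assumed about an associated graded ring.
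\end{abstract}

\section{Introduction}
Let $A$ be a finitely generated algebra over a field $k$, and let $V$ be a finite dimensional subspace that contains $1$ and generates $A$. We say that $A$ has \emph{quadratic growth} if $\dim V^n$ lies between two positive multiples of $n^2$. Such an algebra has Gelfand-Kirillov (GK) dimension $2$; see \cite{KL} for background. If it is a domain, it has a quotient division algebra $Q(A)$, which plays the part of the function field of a surface.

A central problem in the subject is to determine which division algebras arise in this way. Artin \cite{Ar} proposed a list, working in the setting of graded domains. Apart from algebras that are finite over their centres, it consists of division algebras built from a derivation of a curve, an automorphism of a curve, or a translation of an elliptic curve. Over $\overline{\mathbb F}_p$ all of these constructions produce algebras that satisfy a polynomial identity (PI algebras, for short). Over this field, therefore, the expected answer is that every noncommutative surface is finite over its centre.

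The results known in this direction either assume extra structure or describe subalgebras. Artin and Stafford \cite{AS} classified the graded domains of GK dimension $2$. Bell and Smoktunowicz \cite{BS} treated domains with a locally nilpotent derivation in characteristic zero. Bell \cite{B2} proved that in positive characteristic a filtered deformation of a commutative domain of dimension two is PI. For an arbitrary domain of quadratic growth, Smoktunowicz \cite{Sm} studied centralizers. Bell \cite{B1} showed that, over an algebraically closed field and in GK dimension less than $3$, a division subalgebra of $Q(A)$ is commutative or has finite index. Our main result describes $Q(A)$ itself.

\begin{thm}\label{main}
Let $k=\overline{\mathbb F}_p$, and let $A$ be a finitely generated $k$-algebra that is a domain. If $\dim V^n=O(n^2)$, then $A$ satisfies a polynomial identity.
\end{thm}

Every other algebraically closed field contains a nonzero element $q$ that is not a root of unity. The quantum plane $k\langle x,y\rangle/(xy-qyx)$ then shows that the theorem fails over that field. Over $\overline{\mathbb F}_p$ we obtain a complete birational classification.

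\begin{cor}\label{cor1}
Let $k=\overline{\mathbb F}_p$. A division $k$-algebra is the quotient division algebra of a finitely generated domain of quadratic growth if and only if it is finite dimensional over its centre and its centre is the function field of a surface over $k$.
\end{cor}

The theorem also applies to many graded algebras of the kind considered by Artin.

\begin{cor}\label{cor2}
Let $R$ be a connected graded domain over $\overline{\mathbb F}_p$, generated in degree one, with $\dim R_n=O(n^2)$. If $R$ has a nonzero homogeneous normal element of positive degree, then the degree zero part of its graded quotient ring is finite dimensional over its centre.
\end{cor}

We argue by contradiction. Section 2 studies the module $Ak(x)$, for a non-scalar $x\in A$. It has linear growth and should be thought of as a generic curve on the surface. In Section 3 we compare an increasing and a decreasing filtration of this module, and deduce that $A$ embeds in a matrix ring over a skew Laurent polynomial ring $K[T^{\pm1};\sigma]$. The model for this step is the construction of a three-term recurrence from a moment functional, and the periodicity comes from Poincar\'e recurrence.

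In Section 4 we specialize $\sigma$ to a power of Frobenius, using a theorem of Hrushovski \cite{Hr}. This use of Frobenius to find periodic points follows Borisov and Sapir \cite{BoS}. It gives infinitely many quotients of $A$ of GK dimension one. A count in the style of Siegel's lemma then shows that there are too many of them. That last step is analogous to Jouanolou's theorem \cite{J} that a foliation with infinitely many invariant hypersurfaces has a first integral. Section 5 contains concluding remarks.

\section{Modules of linear growth}
Until the proof of Theorem \ref{main} is complete, we assume that $k=\overline{\mathbb F}_p$ and that $A$ is a domain which is \emph{not} PI, with $\dim V^n\le Cn^2$ for all $n\ge1$. We put $D=Q(A)$ and fix $x\in V\setminus k$. This element is transcendental over $k$.

For a field $\Omega\supseteq k$ we write $A_\Omega=A\otimes_k\Omega$ and $V^n_\Omega=V^n\otimes_k\Omega$. Since $k$ is algebraically closed, $A_\Omega$ is a domain. Dimensions of subspaces of $A_\Omega$-modules are taken over $\Omega$. We call an $A_\Omega$-module \emph{torsion-free} if every nonzero element of $A$ acts injectively on it. As $A$ is not PI, a torsion-free module has no nonzero finite dimensional submodule. In particular, $\dim V_\Omega^nm>n$ for each of its nonzero elements $m$. All results of this section hold equally for right modules.

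\begin{rem}\label{count}
Let $N_0$ be a finite dimensional subspace generating an $A_\Omega$-module, with $\dim V^nN_0\le cn$ for large $n$. In any chain of submodules, at most $c$ of the successive quotients are nonzero and have no nonzero finite dimensional submodule.
\end{rem}
Indeed, $t$ such quotients force $\dim V^nN_0\ge tn-O(1)$.

\begin{lem}\label{growth}
Let $\delta\geq 1$ and $0\ne\tau\in V^\delta_\Omega$. For $n\ge1$, the image of $V_\Omega^n$ in $A_\Omega/A_\Omega\tau$ has dimension at most $4C\delta n$. Moreover, $\dim V^n\ge n^2/4$.
\end{lem}
\pf Let $f(i)=\dim V^i$, with $f(i)=0$ for $i<0$. The dimension $g(i)$ of the image of $V^i_\Omega$ is non-decreasing in $i$ and is at most $f(i)-f(i-\delta)$. Hence
\[ng(n)\le\sum_{i=n+1}^{2n}g(i)\le\delta f(2n)\le4C\delta n^2.\]
The module $Ak(x)$ is torsion-free, so there are $v_0,\dots,v_n\in V^n$ that are right linearly independent over $k(x)$. The elements $v_ix^j$ with $0\le i,j\le n$ are then independent over $k$. Thus $f(2n)\ge(n+1)^2$, which gives the second assertion. \qed

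\vskip2mm
Let $M=Ak(x)\subseteq D$. To distinguish the two actions of $x$, we write $\lambda$ for right multiplication by $x$. Then $M$ is a cyclic $A_{k(\lambda)}$-module whose generator $1$ is killed by $x-\lambda$. For $\Omega\supseteq k(\lambda)$ we put $M_\Omega=M\otimes_{k(\lambda)}\Omega$. This module is torsion-free, and
\begin{equation}\label{lin}
n<\dim V^n_\Omega\cdot1\le4Cn\qquad(n\ge1).
\end{equation}

\begin{lem}\label{cent}
The centralizer $F$ of $x$ in $D$ is a field, and $[F:k(x)]\le4C$. The centralizer of every element of $F\setminus k$ is $F$.
\end{lem}
\pf Smith and Zhang \cite{SZ} proved that the centre of the quotient division algebra of a finitely generated non-PI Ore domain $A$ has GK dimension at most ${\rm GKdim}(A)-2$. So $D$ has centre $k$, and each $f\in D\setminus k$ is transcendental over the centre. The centralizer of $f$ therefore has infinite index \cite[\S3.3]{Co}. It is commutative by the theorem of Bell quoted in the introduction \cite[Theorem 1.4]{B1}. This proves everything except the bound.

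Take $c_1,\dots,c_t\in F$ independent over $k(x)$, and choose $s$ and $0\ne d\in A$ with all $c_ld\in V^s$. Take $v_0,\dots,v_n\in V^n$ right independent over $F$. The elements $v_ix^jc_ld$ with $0\le i,j\le n$ lie in $V^{2n+s}$ and are independent over $k$. Hence $t(n+1)^2\le C(2n+s)^2$ for all $n$, and so $t\le4C$. \qed

\vskip2mm
For a $k$-embedding $\iota\colon F\to\Omega$ we put $D^\iota=D\otimes_{F,\iota}\Omega$. We also put $C_1=16C^2$.

\begin{lem}\label{kernel}
The module $D^\iota$ is simple over $D\otimes_k\Omega$. A nonzero $\tau\in V^\delta_\Omega$ has kernel of dimension at most $4C\delta$ on $D^\iota$, and of dimension at most $C_1\delta$ on $M_\Omega$.
\end{lem}
\pf As a $D\otimes_kF$-module, $D$ is simple with endomorphism ring $F$. By the density theorem, $D\otimes_kF$ is dense in the ring of $F$-linear maps of $D$. It follows that $D\otimes_k\Omega$ is dense in the ring of $\Omega$-linear maps of $D^\iota$. In particular $D^\iota$ is simple.

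Let $m_1,\dots,m_t\in D^\iota$ be independent elements killed by $\tau$. For each $i$, some element of $D\otimes_k\Omega$ kills $m_1,\dots,m_{i-1}$ but not $m_i$. After clearing denominators we may take it in $A_\Omega$. So the cyclic module $A_\Omega(m_1,\dots,m_t)$ has a chain with $t$ nonzero torsion-free quotients. It is a quotient of $A_\Omega/A_\Omega\tau$, so $t\le4C\delta$ by Remark \ref{count} and Lemma \ref{growth}.

For the last bound we may assume that $\Omega$ is algebraically closed. Then $M_\Omega$ lies in $D\otimes_{k(x)}\Omega$, which has a filtration with $[F:k(x)]$ quotients of the form $D^\iota$. \qed

\vskip2mm
The next lemma is the first place where the nature of $k$ matters.

\begin{lem}\label{torsion}
If $d\in A$ and $k(x)dk(x)$ is finite dimensional as a right $k(x)$-vector space, then $d\in F$.
\end{lem}
\pf Let $X$ be the smooth projective curve with function field $F$, and let $\Omega$ be an algebraic closure of $F$. By a \emph{correspondence} we mean an irreducible curve $\Gamma\subseteq X\times X$ that dominates both factors. These are in bijection with the maximal ideals $\mathfrak m_\Gamma$ of $F\otimes_kF$, a ring which acts on $D$ by left and right multiplication. Each pair $(\iota',\iota)$ of $k$-embeddings $F\to\Omega$ lies on a unique correspondence. Call a nonzero $m\in D^\iota$ an \emph{$\iota'$-eigenvector} if $fm=\iota'(f)m$ for all $f\in F$. We make two observations.

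(i) An $\iota'$-eigenvector $m$ determines an isomorphism $D^{\iota'}\to D^\iota$ with $1\mapsto m$, because both modules are simple. Now any nonzero eigenspace of $x$ on $D^\iota$ is finite dimensional and $F$-stable, so it contains such an $m$. The kernel of $x-\iota'(x)$ on $D^{\iota'}$ is $F\otimes_F\Omega$. Hence every eigenspace of $x$ on $D^\iota$ is a line.

(ii) Suppose that $(\iota',\iota)$ lies on $\Gamma$, that $U\subseteq D$ is a right $F$-subspace, and that $U\otimes_{F,\iota}\Omega$ contains an $\iota'$-eigenvector $m$. The smallest right $F$-subspace whose extension to $\Omega$ contains $m$ is stable under left multiplication by $F$, and it is killed by $\mathfrak m_\Gamma$. So $U$ contains a sub-bimodule isomorphic to $k(\Gamma)$.

The element $d$ is killed by a nonzero element of $k(x)\otimes_k k(x)$, so the $F\otimes_kF$-module $FdF$ has finite length. Let $\Sigma_1$ consist of the correspondences in its support together with the diagonal. Choose $s\ge 1$ with $k(x)dk(x)\subseteq V^sk(x)\cap k(x)V^s$.

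Suppose that $(\iota',\iota)$ lies on a correspondence in the support. Then $FdF\otimes_{F,\iota}\Omega$ contains an $\iota'$-eigenvector. This space is the sum of the left $F$-translates of $k(x)dF\otimes_{F,\iota}\Omega$, so $\iota'(x)$ is also an eigenvalue of $x$ on the latter space. By (i), the $\iota'$-eigenvector lies in $V^s_\Omega\cdot1$. The same conclusion is trivial for the diagonal.

Let $\Sigma_n$ be the set of correspondences that occur in compositions of $n$ members of $\Sigma_1$. Composing the isomorphisms in (i), we find an $\iota'$-eigenvector in $V^{sn}_\Omega\cdot1\subseteq D^\iota$ whenever $(\iota',\iota)$ lies on a member of $\Sigma_n$. By (ii), the members of $\Sigma_n$ have total degree at most $\dim_FV^{sn}F\le4Csn$ over the second factor. By left-right symmetry, the same bound holds over the first factor.

Choose a finite field $\mathbb F_q$ over which $X$ and the members of $\Sigma_1$ are defined. The union of the members of $\Sigma_{n+1}\setminus\Sigma_n$ is defined over $\mathbb F_q$, and its bidegree is bounded by a fixed constant for infinitely many $n$. There are only finitely many curves over $\mathbb F_q$ of bounded bidegree in $X\times X$. Hence $\Sigma_{n+1}=\Sigma_n$ for some $n$, and this $\Sigma_n$ is closed under composition.

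Let $O(\iota)$ be the finite set of $\iota'$ for which $(\iota',\iota)$ lies on a member of $\Sigma_n$. If $\iota'\in O(\iota)$, then $O(\iota')\subseteq O(\iota)$. Equality holds, because ${\rm Aut}(\Omega/k)$ is transitive on embeddings and so all these sets have the same size. The polynomial $\prod_{\iota'\in O(\iota)}(t-\iota'(x))$ has a coefficient outside $k$. This coefficient is fixed by ${\rm Aut}(\Omega/\iota(F))$, so a $p$-power of it equals $\iota(f)$ for some $f\in F\setminus k$. It is also fixed by any automorphism carrying $\iota$ to a member $\iota'$ of $O(\iota)$, so $\iota'(f)=\iota(f)$. Thus $f\otimes1-1\otimes f$ lies in $\mathfrak m_\Gamma$ for all $\Gamma\in\Sigma_1$, and it acts nilpotently on $FdF$. Some $p$-power of $f$ therefore commutes with $d$, and $d\in F$ by Lemma \ref{cent}. \qed

\vskip2mm
For $\mu\in\Omega$ transcendental over $k(\lambda)$ and $j\ge0$, we define
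\[H^j_\mu=\{m\in M_\Omega: V^jm\subseteq(x-\mu)M_\Omega\}.\]
These subspaces decrease with $j$, and $VH_\mu^{j+1}\subseteq H_\mu^j$.

\begin{lem}\label{flag}
\begin{enumerate}
\item The $\Omega[x]$-torsion submodule of $M_\Omega$ has dimension at most $4C$.
\item The codimension of $H^j_\mu$ in $M_\Omega$ is at most $C_1(j+1)$.
\item If $k(\lambda)\subseteq\Omega_1\subseteq\Omega$ and $\mu$ is transcendental over $\Omega_1$, then every element of $M_{\Omega_1}\cap H^0_\mu$ is $\Omega_1[x]$-torsion.
\end{enumerate}
\end{lem}
\pf By Lemma \ref{torsion}, the $k(\lambda)[x]$-torsion submodule of $M$ lies in $F$. This gives (1). In the situation of (3) we have $M_\Omega/H^0_\mu=M_{\Omega_1}\otimes_{\Omega_1[x]}\Omega$, where $x\mapsto\mu$ embeds $\Omega_1[x]$ in $\Omega$. This gives (3).

It also shows that the codimension of $H^0_\mu$ is the rank of $M$ over $k(\lambda)[x]$, which is at most $4C$ by (\ref{lin}). Each functional $\psi$ vanishing on $H^0_\mu$ satisfies $\psi(x-\mu)=0$ in the dual right module. So $\dim\psi V_\Omega^j\le4Cj$ for $j\geq 1$ by Lemma \ref{growth}, and (2) follows. \qed

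\section{An embedding in difference operators}
A \emph{chain of order $J$ and length $L$} consists of a field $\Omega\supseteq k(\lambda)$, elements $\mu_1,\dots,\mu_J\in\Omega$ that are algebraically independent over $k(\lambda)$, and nonzero finite dimensional subspaces
\[Y_1,\dots,Y_L\subseteq M_\Omega\cap H^0_{\mu_1}\cap\dots\cap H^0_{\mu_J}\qquad\text{with}\qquad VY_i\subseteq Y_{i+1}\quad(i<L).\]
The $Y_i$ increase strictly, since $M_\Omega$ is torsion-free. The \emph{size} of the chain is $\dim Y_L$. Let $s(J,L)$ be the least size of such a chain, and put
\[c(J)=\liminf_{L\to\infty}s(J,L)/L.\]

\begin{lem}\label{order}
The numbers $c(J)$ are finite and non-decreasing, and they tend to infinity.
\end{lem}
\pf Monotonicity is clear. Put $i=JC_1L$. By (\ref{lin}) and Lemma \ref{flag}(2), the spaces
\[Y_t=(V_\Omega^{i+t}\cdot1)\cap H^{L-t}_{\mu_1}\cap\dots\cap H^{L-t}_{\mu_J}\qquad(1\le t\le L)\]
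are nonzero and form a chain of size at most $4C(i+L)$. So $c(J)$ is finite.

Now suppose that $c(J)<c$. We bound $J$ in terms of $c$. Choose $\delta$ with $\delta^2/4\ge3c\delta+4C+2$, and take a long chain of order $J$ and size at most $cL$. We may assume that $\Omega$ is algebraically closed. There is an $i\ge L/2$ with $\dim Y_{i+\delta}/Y_i\le3c\delta$. Choose $Y'\subseteq Y_i$ of codimension at most $4C$ that contains no nonzero $\Omega[x]$-torsion element.

The equation $\tau m=0$ on $\mathbb P(V^\delta_\Omega)\times\mathbb P(Y')$ consists of $\dim Y_{i+\delta}$ bilinear equations. By Lemma \ref{growth} and the choice of $\delta$, this number is at most the dimension of the variety. So there is a solution $(\tau,m)$.

The kernel of $\tau$ is defined over the field generated over $k(\lambda)$ by the coefficients of $\tau$, and it has dimension at most $C_1\delta$. Hence $m\in M_{\Omega_1}$ for a subfield $\Omega_1$ of transcendence degree at most $C\delta^2+C_1\delta$ over $k(\lambda)$. By Lemma \ref{flag}(3), each of $\mu_1,\dots,\mu_J$ is algebraic over $\Omega_1$. Thus $J\le C\delta^2+C_1\delta$. \qed

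\vskip2mm
Put $C_2=4C_1$. By Lemma \ref{order} we can fix $J$ so that $c=c(J)$ satisfies
\begin{equation}\label{choice}
c\ge4C_1(C_2+2)\qquad\text{and}\qquad c(J+1)>c.
\end{equation}
Fix a sequence of chains $(Y_i)$ of order $J$ with $L\to\infty$ and size $cL+o(L)$. Put $Y_0=0$ and $d(i)=\dim Y_i$. Initial segments of chains are chains, so $d(i)\ge ci-o(L)$ uniformly in $i$. Consequently
\begin{equation}\label{final}
d(L)-d(i)\le c(L-i)+o(L)\qquad(0\le i\le L).
\end{equation}

For each chain, adjoin a new indeterminate $\mu$ to $\Omega$ and pass to the algebraic closure, which we again call $\Omega$. Write $H^j=H^j_\mu$ and $H^{-1}=M_\Omega$, and let $h(j)$ be the codimension of $H^j$. Choose a basis of $Y_L$ adapted to both filtrations. Each basis vector then has a \emph{column} $a\in\{1,\dots,L\}$ and a \emph{row} $b\in\{-1,0,1,\dots,\infty\}$, and $Y_i\cap H^j$ is spanned by the basis vectors with $a\le i$ and $b\ge j$.

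Let $u(j)$ be the least $i$ with $Y_i\cap H^j\ne0$, or $\infty$ if there is none. This is a non-decreasing function of $j$. Call $j\ge0$ \emph{regular} if
\[h(j)-h(j-n)\le C_2n\qquad(1\le n\le j).\]
The next lemma shows that $u$ takes many different values on regular integers.

\begin{lem}\label{front}
There is an $\varepsilon>0$ such that, for all large $L$ in our sequence, there are $g\ge\varepsilon L$ pairs $(i_\alpha,j_\alpha)$ with
\[i_1<\dots<i_g\le L/2,\qquad L\le j_1<\dots<j_g\le(c+1)L,\]
for which $j_\alpha$ is regular and $u(j_\alpha)=i_\alpha$.
\end{lem}
\pf Suppose that $j\ge 0$ and $u(j+1)\le L/2$. We claim that row $j$ is not empty. Otherwise $Y_L\cap H^j=Y_L\cap H^{j+1}$. The spaces $Y_t\cap H^{j+1}$ with $u(j+1)\le t\le L$ then form a chain of order $J+1$ and of length $\ell\ge L/2$. By (\ref{final}), its size is at most $c\ell+o(L)$. For large $L$ this contradicts $c(J+1)>c$.

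So there is a largest $R$ with $u(R)\le L/2$, the rows $0,\dots,R-1$ are non-empty, and $R\le d(L)\le(c+1)L$. Since $u(j)\le L/2$ whenever $h(j)<d(\lfloor L/2\rfloor)$, we also have $R\ge cL/(2C_1)-o(L)$.

A non-regular $j$ is the right end of an interval $(j-n,j]$ on which $h$ increases by more than $C_2n$. Choosing such intervals greedily from the right, we cover the non-regular integers in $[0,R]$ by disjoint intervals of total length at most $h(R)/C_2\le(R+1)/4$. By (\ref{choice}), there are therefore at least $(C_2+2)L$ regular integers in $[L,R)$ when $L$ is large.

Let $i_1<\dots<i_g$ be the values of $u$ on the regular integers in $[L,R]$. Let $j_\alpha$ be the largest of these integers with $u(j_\alpha)=i_\alpha$. It remains to bound $g$ from below. Put
\[i_{g+1}=L+1,\qquad n_\alpha=i_{\alpha+1}-i_\alpha,\qquad B_\alpha=Y_{i_{\alpha+1}-1}\cap H^{j_\alpha}.\]
The basis vectors of $B_\alpha$ lie in the columns $[i_\alpha,i_{\alpha+1})$. The spaces $Y_{i_\alpha+t}\cap H^{j_\alpha-t}$ with $0\le t<n_\alpha$ form a chain of order $J+1$ and length $n_\alpha$. By regularity, its size is at most $\dim B_\alpha+C_2n_\alpha$.

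There is a constant $n_0$ such that $s(J+1,n)\ge cn$ for all $n\ge n_0$. Hence
\[\sum_\alpha\dim B_\alpha\ge(c-C_2)(L+1-i_1)-cn_0g.\]
Comparing with (\ref{final}), we see that at most $C_2L+cn_0g+o(L)$ basis vectors in the columns $[i_1,L]$ lie in no $B_\alpha$.

On the other hand, let $j\in[L,R)$ be regular and different from all the $j_\alpha$. Row $j$ contains a basis vector, and its column is at least $u(j)\ge i_1$. If this vector were in $B_\alpha$, we would have $j>j_\alpha$ and $u(j)<i_{\alpha+1}$, contrary to the choice of $j_\alpha$. So
\[(C_2+2)L-g\le C_2L+cn_0g+o(L),\]
and the result follows. \qed

\vskip2mm
We now take the ultraproduct of all these data along a nonprincipal ultrafilter on our sequence, and we keep the notation $Y_i$, $H^j$, $i_\alpha$, $j_\alpha$. The ultraproduct $K$ of the fields $\Omega$ is algebraically closed and has uncountable transcendence degree. The ultraproduct of the modules $M_\Omega$ is a torsion-free $A_K$-module, whose $K[x]$-torsion submodule has dimension at most $4C$.

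The indices $\alpha$ now range over the ultraproduct of the sets $\{1,\dots,g\}$. Normalized counting measure on internal sets (ultraproducts of subsets) extends to a countably additive probability measure, the Loeb measure \cite{Lo}. It is invariant under $\alpha\mapsto\alpha+1$. Below, $n,m,s$ are ordinary natural numbers, and ``finite'' has its ordinary meaning.

Given $\alpha$, write $i=i_\alpha$ and $j=j_\alpha$, and define
\[E_n=Y_{i+n}\cap H^{j-n},\qquad G=\bigcup_{n\ge0}E_n,\qquad X=G\cap Y_i,\qquad Z=G\cap H^j.\]
Then $E_0\ne0$ and $VE_n\subseteq E_{n+1}$. So $G$ is a nonzero torsion-free $A_K$-module.

\begin{lem}\label{typical}
The following hold for almost every $\alpha$.
\begin{enumerate}
\item The differences $i_{\alpha+n}-i_\alpha$ and $j_{\alpha+n}-j_\alpha$ are finite for every $n$. In particular, $\alpha$ and $\alpha+n$ give the same module $G$.
\item $\dim E_n=O(n)$.
\item There are $n$ and $s$ such that $E_n$ contains every basis vector of $G$ in column $i+1$ or in row $j-1$, and such that $W=V^sE_n$ satisfies $VW\subseteq W+X+Z$.
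\end{enumerate}
\end{lem}
\pf Statement (1) holds because $i_g$ and $j_g$ are $O(g)$.

For any $\kappa>0$, the covering argument used above shows that at most $d(L)/\kappa$ integers $i$ satisfy $d(i+n)-d(i-1)>\kappa(n+1)$ for some $n$. Since $Y_{i-1}\cap H^j=0$ and $j$ is regular,
\[\dim E_n\le d(i+n)-d(i-1)+C_2n.\]
This proves (2). It also shows that column $i+1$ is finite for almost every $\alpha$. Row $j-1$ is finite by regularity. So we can choose $n$ as in (3), and then $V(X+Z)\subseteq X+Z+E_n$.

Put $U_s=V^sE_n+X+Z$. We have $U_{s+1}=VU_s+U_s$. If no $s$ has the property in (3), then $\dim U_s/(X+Z)\ge s$ for all $s$. Let $q_m(\alpha)$ be the number of basis vectors whose column $a$ and row $b$ satisfy
\[i<a\le i+m,\qquad j-m\le b<j.\]
This is the dimension of $(E_m+X+Z)/(X+Z)$. So the failure of (3) gives $q_m(\alpha)\ge m-n$ for all $m$. We show that this happens only on a null set.

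Define the \emph{offset} of a basis vector in column $a$ and row $b$ to be the number of $\beta$ with $i_\beta<a$ and $j_\beta>b$. A vector of offset $t$ is counted by $q_m(\alpha)$ for at most $t$ values of $\alpha$. If it is counted for some $\alpha$, then $t\le2m$. Indeed, at most $m$ indices $\beta\ge\alpha$ have $i_\beta<a$, and at most $m$ indices $\beta<\alpha$ have $j_\beta>b$.

Let $\nu_t$ be the ultralimit of the number of basis vectors of offset $t$ divided by $g$. Then $\sum_t\nu_t\le(c+1)/\varepsilon$. The mean of $q_m$ is at most $\sum_{t\le2m}t\nu_t$, which is $o(m)$. Hence the measure of $\{\alpha:q_m(\alpha)\ge m/2\}$ tends to zero as $m\to\infty$, as required. \qed

\vskip2mm
For an automorphism $\sigma$ of $K$, let $K[T^{\pm1};\sigma]$ be the skew Laurent polynomial ring in which $Ta=\sigma(a)T$. It is a left and right Euclidean domain.

\begin{prop}\label{embed}
There are a $k$-automorphism $\sigma$ of $K$ and a free module $\cY$ of finite rank $r\ge1$ over $\cR=K[T^{\pm1};\sigma]$ on which $A$ acts by $\cR$-linear maps. As an $A_K$-module, $\cY$ is torsion-free, and some element of $\cY$ is not $K[x]$-torsion.
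\end{prop}
\pf For $\alpha$ as in Lemma \ref{typical}, take the least $n$ and then the least $s$ allowed by (3), and put $m=n+s+1$. List the basis vectors of $E_m$ as $w_1,\dots,w_t$, in an order fixed before taking the ultraproduct. Let
\[\mathcal N(\alpha)=\Big\{(a_1,\dots,a_t)\in A_K^t:\sum a_lw_l=0\Big\}.\]

We claim that these modules fall into countably many orbits under ${\rm Aut}(K/k)$. Define the saturation of a submodule $\mathcal N\subseteq A_K^t$ to be the set of $a$ such that $ba\in\mathcal N$ for some nonzero $b\in A$. It is a submodule by the Ore condition, and $\mathcal N(\alpha)$ is saturated. By Lemma \ref{typical}(2) and Lemma \ref{growth}, each $w_l$ is killed by a nonzero $\tau_l\in A_K$, and $\bigoplus_lA_K/A_K\tau_l$ has linear growth. By Remark \ref{count}, chains of saturated submodules containing $\bigoplus_lA_K\tau_l$ have bounded length. So $\mathcal N(\alpha)$ is the saturation of a finitely generated submodule, and it is determined by a finite tuple of elements of $K$. As $k$ is countable, finite tuples form countably many orbits. This proves the claim.

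The set of $\alpha$ giving a prescribed orbit is measurable. To see this, intersect $\mathcal N(\alpha)$ with $(V_K^l)^t$ for each $l$, and put these subspaces in reduced echelon form. The orbit is determined by the pivot positions and by the polynomial relations over $k$ among the countably many entries. These are countably many internal conditions on $\alpha$.

Partition the indices according to $n$, $s$, $t$, the orbit of $\mathcal N(\alpha)$, and the record of which $w_l$ lie in $E_n$ and which lie in $X$. There are countably many classes, and they are measurable, so one has positive measure. By Poincar\'e recurrence it contains two indices $\alpha$ and $\alpha'$ whose difference $\alpha'-\alpha$ is finite and at least $m$. We use primes for the objects attached to $\alpha'$. Then $G'=G$, $i'\ge i+m$ and $j'\ge j+m$.

For some $\sigma\in{\rm Aut}(K/k)$ there is an $A$-linear, $\sigma$-semilinear bijection
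\[\theta\colon A_KE_m\longrightarrow A_KE'_m,\qquad\theta(w_l)=w'_l.\]
It satisfies $\theta(W)=W'$ and $\theta(E_m\cap X)=E'_m\cap X'$.

Consider the nonzero finite dimensional space $B=(X'\cap Z)+W$. A basis vector of $G\cap Y_{i'+1}\cap H^{j-1}$ lies in $X'\cap Z$, in row $j-1$, or in column $i'+1$. Hence
\[V(X'\cap Z)\subseteq(X'\cap Z)+E_n+E'_n\subseteq B+\theta(W).\]
Since $VW\subseteq E_m$ and our basis is adapted to $E_m$, $X$ and $Z$, Lemma \ref{typical}(3) gives
\[VW\subseteq W+(E_m\cap X)+(E_m\cap Z).\]
Because $i'\ge i+m$ and $j'\ge j+m$, both $E_m\cap Z$ and $\theta(E_m\cap X)=E'_m\cap X'$ lie in $X'\cap Z$.

Now form the quotient of $\cR\otimes_KG$ by the $\cR$-submodule generated by the elements $T\otimes w-1\otimes\theta(w)$, for $w\in A_KE_m$. The algebra $A$ acts on this quotient by $\cR$-linear maps. A nonzero element of the submodule involves at least two powers of $T$, so $G$ embeds in the quotient. It still embeds after we factor out the elements that are killed by a nonzero element of $A$.

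In the resulting torsion-free module $T$ extends $\theta$. The inclusions above give
\[VB\subseteq B+TB+T^{-1}B.\]
So $\cY=\cR B$ is $A$-stable. Its $\cR$-torsion submodule is finite dimensional over $K$ and $A$-stable, and hence zero. Thus $\cY$ is free over $\cR$, of finite nonzero rank. Finally, $\cY$ contains the infinite dimensional submodule $A_KB$ of $G$, which cannot consist of $K[x]$-torsion elements. \qed

\section{Quotients of GK dimension one}
Fix an $\cR$-basis $e_1,\dots,e_r$ of $\cY$. Every endomorphism of $\cY$ has a \emph{diagonal form}: it is the product of an invertible matrix, a diagonal matrix and an invertible matrix over $\cR$. The endomorphism is injective exactly when the diagonal entries are nonzero, and then its image has finite codimension over $K$. It is surjective exactly when they are all units, that is, nonzero monomials.

Let $\mu$ be an indeterminate fixed by $\sigma$. On $\cY\otimes_KK(\mu)$ the map $x-\mu$ is injective. It is not surjective, because $\cY$ is not $K[x]$-torsion. In a diagonal form of this map, specialize $\mu$ to an element $\mu_0\in k$ that avoids the zeros and poles of the finitely many nonzero coefficients, including those of the inverse matrices. We find that $x-\mu_0$ is not surjective on $\cY$. Replacing $x$ by $x-\mu_0$, we may assume that $x$ is not surjective on $\cY$.

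We use the following consequence of Hrushovski's twisted Lang-Weil estimate \cite{Hr,SV}; see \cite[Lemma 7.2]{OPS}. \emph{Every finitely generated difference subring of a difference field of characteristic $p$ has a difference homomorphism to $(\overline{\mathbb F}_p,\,a\mapsto a^Q)$, for some power $Q$ of $p$.}

\begin{lem}\label{frob}
Let $c_1,\dots,c_t\in K$, and let $S$ be the $k$-algebra generated by the elements $\sigma^n(c_l)$ with $n\in\mathbb Z$. There are a power $Q$ of $p$ and a $k$-algebra homomorphism $\phi\colon S\to k$ such that $\phi(\sigma^n(c_l))=\phi(c_l)^{Q^n}$ for all $n$ and $l$.
\end{lem}
\pf By the Ritt-Raudenbush basis theorem \cite[Chapter 3]{RC}, the ideal of difference polynomials over $k$ that vanish at $(c_1,\dots,c_t)$ is finitely generated as a perfect difference ideal. It is therefore stable under ${\rm Gal}(k/\mathbb F_q)$ for some $q$, and so it is defined over $\mathbb F_q$. Hence $S=S_0\otimes_{\mathbb F_q}k$, where $S_0$ is the $\mathbb F_q$-algebra generated by the $\sigma^n(c_l)$.

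Apply the quoted result to the difference ring generated by $\mathbb F_q$ and the $c_l$. The homomorphism extends to $S_0$, since Frobenius is bijective on $k$. After composing with a power of Frobenius, we may assume that it is the identity on $\mathbb F_q$. Now extend it $k$-linearly. \qed

\begin{lem}\label{curves}
Let $0\ne b\in A$. There is a nonzero ideal $P$ of $A$ such that:
\begin{enumerate}
\item $A/P$ embeds in a matrix ring over $k[z^{\pm1}]$, and $b$ is regular modulo $P$;
\item the dimension of $k(x)\otimes_{k[x]}A/P^m$ over $k(x)$ tends to infinity with $m$.
\end{enumerate}
\end{lem}
\pf Fix a basis of $V$, and let $A_0$ be the $\mathbb F_p$-algebra that it generates. As $A$ is not PI, the standard polynomial of degree $2r$ has a nonzero value $b_0$ on monomials in this basis.

Choose diagonal forms for $x$, $b$ and $b_0$. Let $c_1,\dots,c_t$ be a list containing the coefficients of the matrices of the basis of $V$, the coefficients of the matrices in these three diagonal forms, and the coefficients of the inverses of the invertible factors. Include also the inverse of every nonzero element just listed. Take $S$, $Q$ and $\phi$ from Lemma \ref{frob}.

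The free $S$-module on the elements $T^ne_l$ is $A$-stable. Let $\cY_\phi$ be the $A$-module obtained from it by applying $\phi$. It is a free module of rank $r$ over $\cR_\phi=k[T^{\pm1};a\mapsto a^Q]$, and $A_0$ acts on it by $\cR_\phi$-linear maps. The diagonal forms specialize. So $x$, $b$ and $b_0$ are injective on $\cY_\phi$, and $x$ is not surjective. In particular, $\cY_\phi$ is not $k[x]$-torsion.

All the $\phi(c_l)$ lie in some field $\mathbb F_{Q^h}$. So the $k$-linear map $z\colon T^ne_l\mapsto T^{n+h}e_l$ commutes with $A$. Let $P$ be the annihilator of $\cY_\phi$. Then $A/P$ embeds in $M_{rh}(k[z^{\pm1}])$, and the image of $b$ has nonzero determinant. This proves (1), and $P\ne0$ because $A$ is not PI.

We next show that $\cY_\phi$ has no nonzero finite dimensional submodule. Suppose that $U$ is one. The image of $A_0$ in ${\rm End}_k(U)$ is a finite ring. It acts faithfully on $\sum_nT^nU$, which is a free $\cR_\phi$-module of rank at most $r$. So it contains at most $r$ nonzero orthogonal idempotents, and its simple quotients are matrix rings of size at most $r$ over finite fields. By the Amitsur-Levitzki theorem, the image of $b_0$ lies in the radical. Then $b_0$ is nilpotent on $U$, a contradiction.

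To prove (2), choose a valuation $v$ of $K$ whose valuation ring contains $S$ and whose maximal ideal meets $S$ in $\ker\phi$. Let $k'$ be its residue field, and put $\overline\cY=\cY_\phi\otimes_kk'$. For $0\ne y\in\cY$, let $v(y)$ be the least valuation of a coordinate of $y$ in the $K$-basis $T^ne_l$. Let $\overline y\in\overline\cY$ be the reduction of a scalar multiple of $y$ of valuation zero. For $a\in A$ we have $v(ay)\ge v(y)$, with equality exactly when $a\overline y\ne0$. In particular, elements of $P$ strictly increase $v$.

Suppose that (2) fails. Then there is an $m_0$ such that $P^{m_0}/P^m$ is a torsion left $k[x]$-module for all $m\ge m_0$. Take $0\ne w\in P^{m_0}$. The subspace $w\cY$ has finite codimension in $\cY$, so its reduction has finite codimension in $\overline\cY$. The $k[x]$-torsion elements of $\overline\cY$ form a subspace of infinite codimension. Hence we can choose $y\in\cY$ such that $\overline{wy}$ is not $k[x]$-torsion.

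For each value $\xi<v(wy)$ of $v$ on $Ay$, the left ideals
\[\{a\in A:v(ay)\ge\xi\}\ \supseteq\ \{a\in A:v(ay)>\xi\}\]
contain $Aw$. Their quotient is a nonzero $A$-submodule of $\overline\cY$, and so it has no nonzero finite dimensional submodule. Applying Remark \ref{count} to $A/Aw$, we see that there are only finitely many such values $\xi$. Since $P$ strictly increases $v$, there is an $m\ge m_0$ such that $v(ay)>v(wy)$ for all $a\in P^m$.

But $f(x)w\in P^m$ for some nonzero polynomial $f$ over $k$, and $v(f(x)wy)=v(wy)$ by the choice of $y$. This contradiction proves (2). \qed

\vskip2mm
We can now prove the results stated in the introduction.
\vskip2mm
\noindent{\bf Proof of Theorem \ref{main}.} Let $\ell$ be a positive integer. By Lemma \ref{curves}, we can choose ideals $P_1,\dots,P_\ell$ successively so that some element of $P_1\cap\dots\cap P_{i-1}$ is regular modulo $P_i$. Each $A/P_i$ has GK dimension at most one. Factoring out an ideal that contains a regular element lowers GK dimension by at least one \cite[Proposition 3.15]{KL}. So $P_i+P_j$ has finite codimension for $i\ne j$.

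In a finitely generated algebra, a product of ideals of finite codimension has finite codimension. It follows that $P_i^m+\prod_{j\ne i}P_j^m$ has finite codimension for every $m$. Therefore the map $A\to\bigoplus_iA/P_i^m$ has finite dimensional cokernel.

Let $\Omega$ be an algebraic closure of $k(x)$, and consider the right $A_\Omega$-module
\[N=\Omega\otimes_{k[x]}A.\]
This is the right-handed version of $M_\Omega$. Finite dimensional $k[x]$-modules vanish on tensoring with $\Omega$, so the map $N\to\bigoplus_iN/NP_i^m$ is onto.

Each $N/NP_i^m$ is finite dimensional, because $A/P_i^m$ has at most linear growth. Its dimension tends to infinity with $m$, by Lemma \ref{curves}(2). Its composition factors are simple modules over the PI algebra $(A/P_i)\otimes_k\Omega$, so their dimensions are bounded independently of $m$. Hence, for every large $s$, there are $A_\Omega$-modules $Z_1,\dots,Z_\ell$ and a surjection
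\[N\longrightarrow Z_1\oplus\dots\oplus Z_\ell,\qquad s\le\dim Z_i\le2s.\]

Choose an integer $\delta$ with $5s\sqrt\ell\le\delta\le6s\sqrt\ell$. By Lemma \ref{growth},
\[\dim V^\delta\ge\delta^2/4>4\ell s^2\ge\sum_i\dim{\rm End}_\Omega(Z_i).\]
So some nonzero $\tau\in V^\delta_\Omega$ kills every $Z_i$.

Let $N_n=1\cdot V^n_\Omega\subseteq N$. Since $\dim N_n\le4Cn$, there are arbitrarily large $n$ with $\dim N_{n+\delta}-\dim N_n\le5C\delta$. For large $n$, the space $N_{n+\delta}/N_n\tau$ maps onto $\bigoplus_iZ_i$. By Lemma \ref{kernel}, the kernel of $\tau$ on $N$ has dimension at most $C_1\delta$. Thus
\[\ell s\ \le\ \dim N_{n+\delta}-\dim N_n\tau\ \le\ (5C+C_1)\delta\ \le\ 6(5C+C_1)s\sqrt\ell.\]
This is false for large $\ell$. So the assumption that $A$ is not PI is untenable. \qed

\vskip2mm
\noindent{\bf Proof of Corollary \ref{cor1}.} A finitely generated domain $A$ of quadratic growth is PI by Theorem \ref{main}. Hence $Q(A)$ is finite dimensional over its centre, which is a finitely generated field of transcendence degree ${\rm GKdim}(A)=2$; see \cite[Chapter 10]{KL}. Conversely, a finite dimensional central division algebra over the function field of a surface has an order that is a finite module over the coordinate ring of an affine surface. This order is a finitely generated domain of quadratic growth. \qed

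\vskip2mm
\noindent{\bf Proof of Corollary \ref{cor2}.} Let $g$ be normal of degree $d>0$, and put $V=R_dg^{-1}$. Then $1\in V$ and $V^n=R_{nd}g^{-n}$. So $A=R[g^{-1}]_0$ is generated by $V$, and $\dim V^n=O(n^2)$. By Theorem \ref{main}, $A$ is PI. The degree zero part of the graded quotient ring of $R$ is $Q(A)$, and the result follows. \qed

\section{Concluding remarks}
Theorem \ref{main} applies, by extension of scalars, to a finitely generated algebra $A$ of quadratic growth over a finite field $\mathbb F_q$, provided that $A\otimes_{\mathbb F_q}\overline{\mathbb F}_q$ is a domain. We have not treated domains over $\mathbb F_q$ that acquire zero divisors over $\overline{\mathbb F}_q$.

Our argument does not classify noncommutative surfaces in characteristic zero, but a large part of it applies there. Apart from Lemma \ref{torsion}, Sections 2 and 3 use only that $k$ is countable and algebraically closed. Over any such field, therefore, a non-PI domain of quadratic growth satisfies at least one of two conclusions. Either $k(x)dk(x)$ is finite dimensional for some $d\in A$ that does not commute with $x$, or $A$ acts faithfully by difference operators as in Proposition \ref{embed}. This may be a useful starting point for the general classification.

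The bound $\dim V^n=O(n^2)$ is used throughout. We do not know whether it can be replaced by ${\rm GKdim}(A)=2$, or by the hypothesis ${\rm GKdim}(A)<3$ of \cite{B1}. Nor do we know how to remove the normal element from Corollary \ref{cor2}. The group algebra of the integral Heisenberg group over $\overline{\mathbb F}_p$ is a domain of GK dimension $4$ that is not PI. This suggests the following statement, which would settle all three questions.

\begin{conj}
A finitely generated domain of GK dimension less than $4$ over $\overline{\mathbb F}_p$ satisfies a polynomial identity.
\end{conj}

\begin{thebibliography}{99}
\bibitem{Ar} M. Artin, Some problems on three-dimensional graded domains, in \emph{Representation theory and algebraic geometry}, London Math. Soc. Lecture Note Ser. 238, Cambridge Univ. Press, 1997, 1--19.
\bibitem{AS} M. Artin and J. T. Stafford, Noncommutative graded domains with quadratic growth, \emph{Invent. Math.} {\bf 122} (1995), 231--276.
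\bibitem{B1} J. P. Bell, Division algebras of Gelfand-Kirillov transcendence degree 2, \emph{Israel J. Math.} {\bf 171} (2009), 51--60; numbering as in arXiv:math/0702119.
\bibitem{B2} J. P. Bell, Filtered deformations of commutative algebras of Krull dimension two, arXiv:2312.05149.
\bibitem{BS} J. P. Bell and A. Smoktunowicz, Rings of differential operators on curves, arXiv:1101.1123.
\bibitem{BoS} A. Borisov and M. Sapir, Polynomial maps over finite fields and residual finiteness of mapping tori of group endomorphisms, \emph{Invent. Math.} {\bf 160} (2005), 341--356.
\bibitem{Co} P. M. Cohn, \emph{Skew fields: theory of general division rings}, Cambridge Univ. Press, 1995.
\bibitem{RC} R. M. Cohn, \emph{Difference algebra}, Interscience, 1965.
\bibitem{Hr} E. Hrushovski, The elementary theory of the Frobenius automorphisms, arXiv:math/0406514.
\bibitem{J} J.-P. Jouanolou, Hypersurfaces solutions d'une \'equation de Pfaff analytique, \emph{Math. Ann.} {\bf 232} (1978), 239--245.
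\bibitem{KL} G. R. Krause and T. H. Lenagan, \emph{Growth of algebras and Gelfand-Kirillov dimension}, revised edition, Graduate Studies in Mathematics 22, Amer. Math. Soc., 2000.
\bibitem{Lo} P. A. Loeb, Conversion from nonstandard to standard measure spaces and applications in probability theory, \emph{Trans. Amer. Math. Soc.} {\bf 211} (1975), 113--122.
\bibitem{OPS} A. Ovchinnikov, G. Pogudin and T. Scanlon, Effective difference elimination and Nullstellensatz, \emph{J. Eur. Math. Soc.} {\bf 22} (2020); numbering as in arXiv:1712.01412.
\bibitem{SV} K. V. Shuddhodan and Y. Varshavsky, The Hrushovski-Lang-Weil estimates, \emph{Algebr. Geom.} {\bf 9} (2022); arXiv:2106.10682.
\bibitem{SZ} S. P. Smith and J. J. Zhang, A remark on Gelfand-Kirillov dimension, \emph{Proc. Amer. Math. Soc.} {\bf 126} (1998), 349--352.
\bibitem{Sm} A. Smoktunowicz, Centers in domains with quadratic growth, \emph{Cent. Eur. J. Math.} {\bf 4} (2006), 644--647.
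\end{thebibliography}
\end{document}
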